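\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Aut{\operatorname{Aut}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\IA{\operatorname{IA}}
\newcommand\im{\operatorname{im}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ev{\operatorname{ev}}
\newcommand\ab{\operatorname{ab}}
\newcommand\alg{\operatorname{alg}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\calM{\mathcal{M}}
\newcommand\calI{\mathcal{I}}
\newcommand\calK{\mathcal{K}}
\newcommand\calG{\mathcal{G}}
\newcommand\calU{\mathcal{U}}
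\newcommand\calO{\mathcal{O}}
\newcommand\calA{\mathcal{A}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fj{\mathfrak{j}}
\newcommand\fn{\mathfrak{n}}

\title[Algebraic cohomology of the Johnson subgroups]{The stable algebraic cohomology of\\ the Johnson subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Johnson subgroups $J_m$ form a descending filtration of the Torelli group of a surface of genus $g$, in which $J_2$ is the Johnson kernel.
We determine the algebraic part of the rational cohomology of every $J_m$, in a stable range that does not depend on $m$.
It is computed by an explicit complex built from the Albanese cohomology of the Torelli group, and it is free over the exterior algebra on Morita's secondary characteristic classes $d_i\in H^{4i-3}(J_2,\Q)$.
In particular, $d_i$ is non-trivial for $g\ge 4i-1$, which solves a problem of Morita, and it remains non-trivial on every Johnson subgroup.
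\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g\ge 3$ with one boundary component, and let $\calM$ be its mapping class group.
The \emph{Torelli group} $\calI$ is defined by the short exact sequence
\begin{gather*}
 1\to \calI\to \calM\to \Sp(2g,\Z)\to 1.
\end{gather*}
More generally, the $m$-th \emph{Johnson subgroup} $J_m$ is the kernel of the action of $\calM$ on the $m$-step nilpotent quotient of the free group $\pi=\pi_1(\Sigma)$.
Thus $J_1=\calI$, and $\calK=J_2$ is the \emph{Johnson kernel}.
The Torelli group is the counterpart for surfaces of the IA-automorphism group $\IA_n$ of a free group.

Johnson \cite{Johnson} proved that
\begin{gather*}
 H_1(\calI,\Q)\cong (\calI/\calK)\otimes\Q\cong U:={\bigwedge}^3H,\quad H=H_1(\Sigma,\Q).
\end{gather*}
The part of the cohomology that comes from this quotient is the \emph{Albanese cohomology}
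\begin{gather*}
 H_A^*(\calI,\Q)=\im\bigl(H^*(\calI^{\ab},\Q)\to H^*(\calI,\Q)\bigr).
\end{gather*}
For $\IA_n$, Katada \cite{Katada} determined the stable Albanese cohomology and showed that it is a quadratic algebra.
For $\calI$, Kupers--Randal-Williams \cite{KRW} computed the algebraic part of the stable cohomology under a finiteness hypothesis.
After work of Minahan--Putman \cite{MP} in degree two, Gaifullin \cite{Gaifullin} proved that the cohomology is finite-dimensional and algebraic in degrees at most $g-2$.
The stable rational cohomology of $\calI$ is therefore known, and it coincides with the Albanese cohomology.

For $J_m$ with $m\ge 2$, the known stable computations mainly concern degree one.
Dimca--Papadima \cite{DP} showed that the first rational homology of the Johnson kernel of a closed surface is finite-dimensional, and Dimca--Hain--Papadima \cite{DHP} and Morita--Sakasai--Suzuki \cite{MSS} computed it.
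Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP} proved finite generation of the Johnson subgroups in large genus.

In higher degrees there is a distinguished family of classes.
The odd Miller--Morita--Mumford class $e_{2i-1}\in H^{4i-2}(\calM,\Q)$ vanishes on $\calK$ for two different reasons, and Morita \cite{MoritaSurvey} used this to define \emph{secondary characteristic classes}
\begin{gather*}
 d_i\in H^{4i-3}(\calK,\Q)^{\calM},\quad i\ge 1.
\end{gather*}
The class $d_1$ is the core of the Casson invariant \cite{MoritaCasson}, and by work of Hain \cite{Hain} it is non-trivial on every $J_m$.
Morita \cite{MoritaSurvey, MoritaProblems} posed the problem of proving that $d_2,d_3,\dots$ are non-trivial.

The aim of this paper is to solve this problem and to compute the stable algebraic cohomology of all the Johnson subgroups.
We write $\Lambda[d_1,d_2,\dots]$ for the exterior algebra with $\deg d_i=4i-3$.

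\begin{theorem}[Theorem \ref{TheoremMorita}, cf.\;{\cite{MoritaSurvey,MoritaProblems}}]\label{introMorita}
 For every $m\ge 2$, the homomorphism
 \begin{gather*}
  \Lambda[d_1,d_2,\dots]\to H^*(J_m,\Q)
 \end{gather*}
 is injective in degrees at most $g-2$.
 In particular, $d_i$ is non-trivial on $J_m$ for $g\ge 4i-1$.
 The same holds for closed surfaces.
\end{theorem}

Theorem \ref{introMorita} follows from a structure theorem.
We call a finite-dimensional $\calM$-module \emph{algebraic} if its composition factors come from rational representations of the algebraic group $\Sp_{2g}$.
For any $\calM$-module $W$, let $W^{\alg}$ be the sum of its algebraic submodules; it contains the invariant part $W^{\calM}$.
Let $\calG_m$ be the Zariski closure of the image of $\calM$ in $\GL(\Q[\pi]/\fj^{m+1})$, where $\fj$ is the augmentation ideal, and let $\calO(\calG_m)$ be its coordinate ring.

\begin{theorem}[Theorem \ref{TheoremMain}]\label{introMain}
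 For every $m\ge 2$, there is an $\calM$-equivariant homomorphism of graded algebras
 \begin{gather*}
  H^*(\calM,\calO(\calG_m))\otimes\Lambda[d_1,d_2,\dots]\to H^*(J_m,\Q)^{\alg}
 \end{gather*}
 that is bijective in degrees at most $g-3$ and injective in degree $g-2$.
\end{theorem}

We then make the answer explicit.
Let $\fn=\bigoplus_{j=1}^{m-1}(J_j/J_{j+1})\otimes\Q$ be the graded Lie algebra of $\calI/J_m$, and let $P=\bigoplus_{p\ge0} P_p$ be the graded dual of its universal enveloping algebra.
For a basis $\{v_j\}$ of $\fn_1=U$ with dual basis $\{v_j^*\}$ of $H^1(\calI,\Q)$, define a differential on $H_A^*(\calI,\Q)\otimes P$ by
\begin{gather}\label{differential}
 \partial(a\otimes f)=\sum_j (v_j^*\cup a)\otimes v_jf.
\end{gather}
Here $P$ is placed in cohomological degree $0$.

\begin{theorem}[Theorem \ref{TheoremAlbanese}]\label{introAlbanese}
 For $g\gg q$ and every $m\ge 2$, the module $H^q(J_m,\Q)^{\alg}$ has an exhaustive filtration by finite-dimensional submodules such that
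 \begin{gather*}
  \gr H^q(J_m,\Q)^{\alg}\cong H^q\bigl(H_A^*(\calI,\Q)\otimes P,\partial\bigr)
 \end{gather*}
 as $\Sp(2g,\Z)$-representations.
 The bound on $g$ does not depend on $m$.
\end{theorem}

For $m=2$, the right-hand side consists of syzygies of the Albanese cohomology over the exterior algebra $\bigwedge^*U^*$, and the case $q=1$ corresponds to the result of \cite{DHP}.
Theorems \ref{introMain} and \ref{introAlbanese} are unconditional, but they concern the algebraic part only: we do not prove that it is the whole of $H^q(J_m,\Q)$.

The proofs use several ideas from earlier work.
The combination of the complex of homologous curves with bounded generation in Proposition \ref{PropFinite} is due to Gaifullin \cite{Gaifullin}; we carry it out over the group ring of $\calI/J_m$.
Borel's vanishing theorem was used to pass from twisted cohomology to the cohomology of Torelli groups in \cite{KRW}, and of $\IA_n$ in \cite{HK,Lindell}.
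The use of coordinate rings as coefficients, and their Hodge theory, are due to Hain \cite{Hain,HainMalcev}.

\section{The stable algebraic cohomology of $J_m$}

In this section, we prove Theorem \ref{introMain}.
All modules are $\Q$-vector spaces, and omitted coefficients are $\Q$.
We fix $g\ge 3$ and $m\ge 2$, and set
\begin{gather*}
 J=J_m,\quad N=\calI/J,\quad \Gamma=\calM/J,\quad S=\Gamma/N=\Sp(2g,\Z).
\end{gather*}

\subsection{Algebraic representations}

Algebraic modules are closed under extensions, duals and tensor products.
They are also closed under subquotients, because $S$ is Zariski dense in $\Sp_{2g}$.
We will use the following two theorems.

\begin{theorem}[Borel \cite{Borel1,Borel2}; see \cite{Tshishiku} for the range]\label{TheoremBorel}
 In degrees less than $g$, the algebra $H^*(S)$ agrees with the polynomial algebra on the odd Chern character classes $\operatorname{ch}_{2i-1}\in H^{4i-2}(S)$ of the Hodge bundle, and $H^*(S,V)=0$ for every non-trivial irreducible rational representation $V$ of $\Sp_{2g}$.
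\end{theorem}

\begin{theorem}[Gaifullin \cite{Gaifullin}]\label{TheoremGaifullin}
 For $q\le g-2$, the module $H_q(\calI)$ is finite-dimensional and algebraic.
\end{theorem}

The statement for $\Sigma$ follows from the one for the closed surface.
Indeed, $\calI$ is an extension of the Torelli group of the closed surface by the fundamental group of its unit tangent bundle.
The latter has homology groups $\Q,H,H,\Q$, so the Hochschild--Serre spectral sequence applies.

\subsection{Modules over the nilpotent quotient}

The Johnson filtration induces a central series of $N$.
By the Johnson homomorphisms, its quotients are lattices in algebraic modules.
Hence $N$ is a finitely generated torsion-free nilpotent group, and the spectral sequences of this series show that each $H^p(N)$ is algebraic.
It also follows that $\Gamma$ is of type $\mathrm{FP}_\infty$, as are $S$ and $\calM$.

Let $R=\Q[N]$, with augmentation ideal $\fa$.
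The ring $R$ is Noetherian, and $\fa$ has the Artin--Rees property \cite[Chapters 10 and 11]{Passman}.
That is, for finitely generated modules $L'\subset L$, the $\fa$-adic topology of $L$ induces that of $L'$.
For a finitely generated $R$-module $L$, set
\begin{gather*}
 L^\vee=\bigcup_{r\ge 1}(L/\fa^rL)^*\subset L^*.
\end{gather*}
This is the space of vectors in $L^*$ that are killed by a power of $\fa$.
By the Artin--Rees property, $L\mapsto L^\vee$ is exact.

\begin{lemma}\label{LemmaAR}
 We have $H^p(N,R^\vee)=0$ for $p>0$.
 For every finitely generated $R$-module $L$, the map $H^*(N,L^\vee)\to H^*(N,L^*)$ is an isomorphism.
\end{lemma}

\begin{proof}
 Since $L$ is finitely generated, the isomorphism $\Hom_R(L,R^*)\cong L^*$ restricts to $\Hom_R(L,R^\vee)\cong L^\vee$.
 Thus $\Hom_R(-,R^\vee)$ is exact on finitely generated modules.
 Applying it to a resolution of $\Q$ by finitely generated free modules gives the first statement.

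 Both $H^*(N,L^\vee)$ and $H^*(N,L^*)$ are contravariant $\delta$-functors of $L$.
 They agree in degree $0$, and both vanish in positive degrees when $L$ is free.
 The second statement follows by dimension shifting.
\end{proof}

\begin{lemma}\label{LemmaAlg}
 Let $L$ be a $\Gamma$-module that is finitely generated over $R$, and suppose that $L/\fa L$ is algebraic.
 Then $L/\fa^rL$ and $H_p(N,L)$ are algebraic for all $r$ and $p$.
\end{lemma}

\begin{proof}
 The module $\fa^rL/\fa^{r+1}L$ is a quotient of $H_1(N)^{\otimes r}\otimes L/\fa L$, which proves the first statement.
 Since $H^p(N)$ is algebraic, induction on the length shows that $H^p(N,V)$ is algebraic for every algebraic $\Gamma$-module $V$.
 The space $H_p(N,L)$ is finite-dimensional because $R$ is Noetherian, and Lemma \ref{LemmaAR} gives
 \begin{gather*}
  H_p(N,L)^*\cong \varinjlim_r H^p(N,(L/\fa^rL)^*).
 \end{gather*}
 Hence $H_p(N,L)^*$ is a quotient of an algebraic module.
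\end{proof}

\subsection{The homology of $J$ as an $R$-module}

For a primitive class $x\in H_1(\Sigma,\Z)$, let $C_x$ be the \emph{complex of homologous curves}.
It is the full subcomplex of the curve complex spanned by the curves that represent $x$ when suitably oriented.
We need two facts.
\begin{enumerate}[(i)]
 \item We have $\widetilde H_j(C_x)=0$ for $j\le g-3$.
 \item There are symplectic transvections $t_1,\dots,t_\ell$ along primitive vectors such that $S=\langle t_\ell\rangle\cdots\langle t_1\rangle$.
\end{enumerate}

For closed surfaces, (i) is a theorem of Minahan \cite{Minahan}.
Capping the boundary gives a simplicial map of curve complexes whose fibers are trees \cite{KLS}, and $C_x$ is the preimage of the corresponding complex of the closed surface.
The two complexes are therefore homotopy equivalent.

For (ii), Tavgen \cite{Tavgen} proved that $S$ is a finite product of root subgroups.
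A long root subgroup is generated by a transvection.
A short root subgroup is generated by a product $t_{x+y}t_x^{-1}t_y^{-1}$ of commuting transvections, where $x$ and $y$ are orthogonal members of a symplectic basis.

\begin{proposition}\label{PropFinite}
 For $q\le g-2$, the module $H_q(J)$ is finitely generated over $R$, and $H_q(J)/\fa^rH_q(J)$ is algebraic for every $r$.
\end{proposition}

\begin{proof}
 We use induction on $q$, the case $q=0$ being clear.

 \emph{Step 1: $H_q(J)$ is finitely generated over $\Q[\Gamma]$.}
 Let $L$ be a $\Gamma$-module that is finitely generated over $R$.
 The spectral sequence
 \begin{gather*}
  H^a(S,\Ext_R^b(L,-))\Rightarrow \Ext^{a+b}_{\Q[\Gamma]}(L,-)
 \end{gather*}
 shows that $\Ext^*_{\Q[\Gamma]}(L,-)$ commutes with filtered colimits.
 Thus $L$ is of type $\mathrm{FP}_\infty$ over $\Q[\Gamma]$ by \cite{Brown}.
 By the induction hypothesis, this applies to $H_j(J)$ for $j<q$.

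 Since $\calM$ is of type $\mathrm{FP}_\infty$, the homology of $J$ is computed by a complex $F_*$ of finitely generated free $\Q[\Gamma]$-modules.
 Its cycles and boundaries satisfy $Z_0=F_0$ and fit into exact sequences
 \begin{gather*}
  0\to B_j\to Z_j\to H_j(J)\to 0,\qquad 0\to Z_{j+1}\to F_{j+1}\to B_j\to 0.
 \end{gather*}
 It follows that $Z_0,\dots,Z_q$ are of type $\mathrm{FP}_\infty$, so $H_q(J)$ is finitely generated.

 \emph{Step 2: the action of a Dehn twist.}
 Let $T$ be the Dehn twist about a non-separating curve of class $x$, and let $G\subset\Gamma$ be generated by $N$ and the image of $T$.
 Call a $G$-module \emph{locally $R$-finite} if each of its elements lies in a $G$-submodule that is finitely generated over $R$.
 Since $R$ is Noetherian, this property passes to subquotients.

 It also passes to extensions.
 Let $0\to L'\to L\to L''\to 0$ be exact with $L'$ and $L''$ locally $R$-finite, and let $z\in L$.
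 Choose a finitely generated $R$-submodule $L_0\ni z$ whose image in $L''$ is $G$-stable.
 Then $T^{\pm1}L_0\subset L_0+L_1$ for some finitely generated $R$-submodule $L_1\subset L'$, and we may take $L_1$ to be $G$-stable.
 The module $L_0+L_1$ is then $G$-stable.

 We claim that $H_q(J)$ is locally $R$-finite.
 Consider the $G$-equivariant spectral sequence
 \begin{gather*}
  E^1_{a,b}=\bigoplus_{\sigma}H_b(J_\sigma)\Rightarrow H^J_{a+b}(C_x),
 \end{gather*}
 where $\sigma$ runs over the $J$-orbits of ordered $a$-simplices and $J_\sigma$ is the stabilizer.
 Let $z\in H_b(J_\sigma)$, and let $T'$ be the twist about a vertex of $\sigma$.
 The twist $T'$ fixes $\sigma$ and centralizes $J_\sigma$, so it fixes $z$.
 Since $T^{-1}T'\in\calI$, the group $G$ is generated by $N$ and $T'$, and hence $Rz$ is $G$-stable.
 Thus the $E^1$-page is locally $R$-finite, and so is $H_q^J(C_x)$.
 By (i), the map $H_q^J(C_x)\to H_q(J)$ is surjective for $q\le g-2$, which proves the claim.

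 \emph{Step 3: finite generation over $R$.}
 By Step 1, there is a finitely generated $R$-submodule $L_0$ that generates $H_q(J)$ over $\Q[\Gamma]$.
 Lift the transvections in (ii) to Dehn twists $T_1,\dots,T_\ell$.
 By Step 2, there are finitely generated $R$-submodules $L_0\subset L_1\subset\dots\subset L_\ell$ such that $L_j$ is stable under $T_j^{\pm1}$.
 Since $\Gamma=N\langle T_\ell\rangle\cdots\langle T_1\rangle$, we obtain $L_\ell=H_q(J)$.

 \emph{Step 4: algebraicity.}
 Consider the spectral sequence
 \begin{gather*}
  E^2_{a,b}=H_a(N,H_b(J))\Rightarrow H_{a+b}(\calI).
 \end{gather*}
 For $b<q$, the term $E^2_{a,b}$ is algebraic by the induction hypothesis and Lemma \ref{LemmaAlg}.
 The term $E^\infty_{0,q}$ is algebraic by Theorem \ref{TheoremGaifullin}.
 Hence $E^2_{0,q}=H_q(J)/\fa H_q(J)$ is algebraic, and Lemma \ref{LemmaAlg} finishes the induction.
\end{proof}

\subsection{The coordinate ring}

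By Magnus's theorem on dimension subgroups of free groups, $\Gamma$ acts faithfully on $\Q[\pi]/\fj^{m+1}$.
Thus $\Gamma$ is a Zariski dense subgroup of the algebraic $\Q$-group $\calG=\calG_m$.
The action on $\fj/\fj^2=H$ gives a surjection $\calG\to\Sp_{2g}$ with unipotent kernel.
The Zariski closure $\calU$ of $N$ is a normal unipotent subgroup of $\calG$, and it is the Malcev completion of $N$.
In particular, $\calO(\calU)\cong R^\vee$.

Set $\calO=\calO(\calG)$.
We regard it as a $\Gamma$-module by $(\gamma f)(y)=f(\gamma^{-1}y)$.
It is a commutative algebra and a union of algebraic submodules.
The action of $\Gamma$ by right translation commutes with this module structure, so it induces an action on cohomology with coefficients in $\calO$.
This is the action on $H^*(\calM,\calO)$ meant in Theorem \ref{introMain}.
Let $\ev:\calO\to\Q$ be evaluation at the identity.

For a finite-dimensional rational representation $V$ of $\calG$, there is the usual isomorphism of $\Gamma$-modules
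\begin{gather}\label{untwist}
 V\otimes\calO\cong\calO^{\oplus\dim V}.
\end{gather}
The $\calU$-torsor $\calG\to\calG/\calU$ is trivial, since $\calU$ is unipotent and the base is affine.
Thus $\calO\cong R^\vee\otimes\calO^N$ as $N$-modules, and Lemma \ref{LemmaAR} gives
\begin{gather}\label{Nacyclic}
 H^p(N,\calO)=0\quad (p>0).
\end{gather}

\subsection{Killing the stable cohomology of $\Sp(2g,\Z)$}

The pullback of $\operatorname{ch}_{2i-1}$ to $\calM$ is a non-zero multiple of $e_{2i-1}$ (see \cite{MoritaSurvey}).
Choose a normalized cocycle $c_i$ on $S$ that represents the multiple of $\operatorname{ch}_{2i-1}$ whose pullback is $e_{2i-1}$.
Let $r$ be the largest integer with $4r-3\le g-2$.

We write $BG$ for the nerve of a group $G$.
Let $Y\to BS$ be the pullback of the path fibration along
\begin{gather}\label{classifying}
 (c_1,\dots,c_r):BS\to\prod_{i=1}^rK(\Q,4i-2).
\end{gather}
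Explicitly, an $n$-simplex of $Y$ is an $n$-simplex $\sigma$ of $BS$ together with normalized cochains $\xi_i\in C^{4i-3}(\Delta^n)$ such that $\delta\xi_i=\sigma^*c_i$ for $1\le i\le r$.
The fiber is $E=\prod_{i=1}^rK(\Q,4i-3)$, and $H^*(E)=\Lambda[x_1,\dots,x_r]$.
The space $Y$ carries tautological cochains $\xi_i$ that satisfy $\delta\xi_i=c_i$ and restrict to cocycles representing $x_i$ on $E$.

Let $Y_\Gamma$ and $Y_{\calM}$ be the pullbacks of $Y$ to $B\Gamma$ and $B\calM$.
We have fibrations
\begin{gather*}
 BN\to Y_\Gamma\to Y,\qquad BJ\xrightarrow{\iota} Y_{\calM}\to Y_\Gamma,\qquad E\to Y_{\calM}\to B\calM.
\end{gather*}
We regard modules over $S$, $\Gamma$ and $\calM$ as local systems on $Y$, $Y_\Gamma$ and $Y_{\calM}$, respectively.
The cohomology of these spaces commutes with filtered colimits of such modules, because the three groups are of type $\mathrm{FP}_\infty$ and $H^*(E)$ is finite-dimensional.

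\begin{lemma}\label{LemmaY}
 If a $\Gamma$-module $W$ is a union of algebraic submodules, then
 \begin{gather*}
  H^p(Y_\Gamma,W\otimes\calO)=0\quad (0<p\le g-2).
 \end{gather*}
\end{lemma}

\begin{proof}
 By Theorem \ref{TheoremBorel}, the map \eqref{classifying} induces an isomorphism on cohomology in degrees at most $g-1$.
 Comparing the Serre spectral sequence of $Y\to BS$ with that of the path fibration, we obtain $H^p(Y)=0$ for $0<p\le g-2$.
 If $V$ is a non-trivial irreducible rational representation of $\Sp_{2g}$, then the same theorem gives $H^p(Y,V)=0$ for $p\le g-1$.
 Hence $H^p(Y,V)=0$ for $0<p\le g-2$ whenever $V$ is a union of algebraic $S$-modules.

 By \eqref{Nacyclic}, we have $H^p(Y_\Gamma,\calO)\cong H^p(Y,\calO^N)$, which proves the lemma for $W=\Q$.
 By \eqref{untwist}, it holds for rational representations of $\Sp_{2g}$.
 The general case follows by taking extensions and unions.
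\end{proof}

\begin{lemma}\label{LemmaInv}
 For every $\Gamma$-module $W$, the map $\ev$ induces an isomorphism
 \begin{gather*}
  (W\otimes\calO)^\Gamma\xrightarrow{\cong}W^{\alg},
 \end{gather*}
 which takes right translation to the given action of $\Gamma$.
\end{lemma}

\begin{proof}
 An invariant element is a regular function $f$ on $\calG$, with values in a finite-dimensional subspace of $W$, such that $f(\gamma y)=\gamma f(y)$ for $\gamma\in\Gamma$.
 By Zariski density, $f$ is determined by $f(1)$.
 The identity $f(\gamma)=\gamma f(1)$ gives the equivariance.
 It also shows that $f(1)$ generates a rational representation of $\calG$, so $f(1)\in W^{\alg}$.

 For surjectivity, we may assume that $W$ is algebraic.
 Since $g\ge3$, Lemma \ref{LemmaY} for $p=1$ shows that the functor $W\mapsto (W\otimes\calO)^\Gamma=H^0(Y_\Gamma,W\otimes\calO)$ is exact on algebraic modules.
 By \eqref{untwist}, it preserves the dimension of each composition factor, and hence the dimension of $W$.
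\end{proof}

\begin{proposition}\label{PropEdge}
 Restriction along $\iota$ followed by $\ev$ defines an equivariant homomorphism of graded algebras
 \begin{gather*}
  \rho:H^*(Y_{\calM},\calO)\to H^*(J)^{\alg}
 \end{gather*}
 that is bijective in degrees at most $g-3$ and injective in degree $g-2$.
\end{proposition}

\begin{proof}
 Take the Serre spectral sequence of $Y_{\calM}\to Y_\Gamma$ with coefficients in a finite-dimensional submodule $V\subset\calO$, and pass to the colimit over $V$.
 This gives
 \begin{gather*}
  E_2^{p,q}=H^p(Y_\Gamma,H^q(J)\otimes\calO)\Rightarrow H^{p+q}(Y_{\calM},\calO).
 \end{gather*}
 By Lemma \ref{LemmaInv}, we have $E_2^{0,q}\cong H^q(J)^{\alg}$, and $\rho$ is the edge homomorphism.
 It therefore suffices to show that $E_2^{p,q}=0$ for $0<p\le g-2$ and $q\le g-2$.

 Set $L=H_q(J)$, so that $H^q(J)=L^*$.
 By Proposition \ref{PropFinite} and Lemma \ref{LemmaAR}, we have $H^*(N,L^*/L^\vee)=0$.
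 As $N$ acts unipotently on each $V$, it follows that $H^*(N,(L^*/L^\vee)\otimes V)=0$.
 The spectral sequence of $Y_\Gamma\to Y$ then gives $H^*(Y_\Gamma,(L^*/L^\vee)\otimes V)=0$, and so
 \begin{gather*}
  E_2^{p,q}\cong H^p(Y_\Gamma,L^\vee\otimes\calO).
 \end{gather*}
 By Proposition \ref{PropFinite}, the module $L^\vee$ is a union of algebraic submodules.
 Lemma \ref{LemmaY} now gives the required vanishing.
\end{proof}

\subsection{The secondary classes and the stable algebraic cohomology of $J_m$}\label{secsecondary}

We recall the definition of $d_i$ from \cite{MoritaSurvey}.
Morita \cite{MoritaExtension} extended the Johnson homomorphism to a crossed homomorphism $k:\calM\to U$, which vanishes on $\calK$.
By Kawazumi--Morita \cite{KM}, there is an $\Sp_{2g}$-invariant linear form $\alpha_i$ on $U^{\otimes(4i-2)}$ such that the cocycle
\begin{gather*}
 c_i'=\alpha_i(k\cup\dots\cup k)
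\end{gather*}
represents $e_{2i-1}$.
Choose a normalized cochain $b_i$ on $\calM$ with
\begin{gather*}
 \delta b_i=c_i-c_i'.
\end{gather*}
Both $c_i$ and $c_i'$ are pulled back from $\calM/\calK$.
Hence $b_i$ restricts to a cocycle on $\calK$, and we set
\begin{gather*}
 d_i=[b_i|_{\calK}]\in H^{4i-3}(\calK).
\end{gather*}
This class is transgressive for the extension $\calK\to\calM\to\calM/\calK$, and so it is $\calM$-invariant.

Our results hold for every choice of $c_i$, $\alpha_i$ and $b_i$.
They also hold if $k$ is replaced by any crossed homomorphism that vanishes on $\calK$ and takes values in a rational representation of $\Sp_{2g}$, provided that $c_i'$ represents $e_{2i-1}$.

\begin{theorem}\label{TheoremMain}
 Restriction to $J$, together with $\ev$, defines an equivariant homomorphism of graded algebras
 \begin{gather*}
  H^*(\calM,\calO)\otimes\Lambda[d_1,d_2,\dots]\to H^*(J)^{\alg}
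 \end{gather*}
 that is bijective in degrees at most $g-3$ and injective in degree $g-2$.
\end{theorem}

\begin{proof}
 Only $d_1,\dots,d_r$ have degree at most $g-2$, so let $i\le r$.
 Since $J\subset\calK$, we may regard $k$ and $c_i'$ as cocycles on $\Gamma$.
 As $E$ is connected, $H^1(\Gamma,U\otimes\calO)$ injects into $H^1(Y_\Gamma,U\otimes\calO)$, which is zero by Lemma \ref{LemmaY}.
 Thus $k\otimes1$ is a coboundary, and hence so is $c_i'\otimes 1$.
 Choose a normalized cochain $\eta_i\in C^{4i-3}(\Gamma,\calO)$ with $\delta\eta_i=c_i'\otimes1$.

 On $Y_{\calM}$, consider the $\calO$-valued cochain
 \begin{gather*}
  u_i=(b_i-\xi_i)\otimes1+\eta_i.
 \end{gather*}
 It is a cocycle, since $\delta u_i=((c_i-c_i')-c_i+c_i')\otimes1=0$.
 A normalized cochain of positive degree pulls back to zero under a constant map.
 The map from $E$ to $B\calM$ is constant, and so are the maps from $BJ$ to $Y$ and to $B\Gamma$.
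 Therefore
 \begin{gather*}
  [u_i]|_E=-x_i\otimes1,\qquad \rho([u_i])=d_i|_J.
 \end{gather*}

 The Serre spectral sequence of $Y_{\calM}\to B\calM$ with coefficients in $\calO$ is multiplicative, and its $E_2$-page is $H^*(\calM,\calO)\otimes\Lambda[x_1,\dots,x_r]$.
 By the first equality, every $x_i$ is a permanent cycle.
 The spectral sequence thus degenerates, and we obtain
 \begin{gather*}
  H^*(Y_{\calM},\calO)\cong H^*(\calM,\calO)\otimes\Lambda[u_1,\dots,u_r].
 \end{gather*}
 The second equality and Proposition \ref{PropEdge} now give the theorem.
\end{proof}

\section{Consequences of the main theorem}

We deduce Theorems \ref{introMorita} and \ref{introAlbanese} from Theorem \ref{TheoremMain}.

\subsection{The non-triviality of the secondary classes}

\begin{theorem}[Cf.\;{\cite{MoritaSurvey,MoritaProblems}}]\label{TheoremMorita}
 Let $m\ge2$.
 The products $d_{i_1}\cdots d_{i_s}$ with $i_1<\dots<i_s$ and of degree at most $g-2$ are linearly independent in $H^*(J_m,\Q)$.
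 The same holds for the Johnson subgroups of the closed surface of genus $g$.
\end{theorem}

\begin{proof}
 The unit of $H^0(\calM,\calO)$ is non-zero, so the first statement follows from Theorem \ref{TheoremMain}.

 For the closed surface, the classes $d_i$ are defined in the same way, using a crossed homomorphism with values in $U/H$.
 Capping the boundary maps $J_m$ into the $m$-th Johnson subgroup of the closed surface.
 The defining cochains pull back to cochains of the kind allowed in Section \ref{secsecondary}.
 The products are therefore linearly independent after pullback to $J_m$, which proves the second statement.
\end{proof}

\begin{remark}
 Let $g\ge 4i-1$.
 By Theorem \ref{TheoremMorita}, the map $H_{4i-3}(J_m)\to H_{4i-3}(\calK)$ is non-zero for every $m\ge2$, although $\bigcap_mJ_m=1$.
 For $i=1$, this is the phenomenon found by Hain \cite{Hain}.
\end{remark}

\subsection{Relation with the Albanese cohomology of the Torelli group}

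Here we compute the factor $H^*(\calM,\calO)$ in Theorem \ref{TheoremMain}.
We say that a statement holds \emph{stably} if it holds up to any given degree once $g$ is large enough with respect to that degree.

By the presentation in \cite{KRW} and Theorem \ref{TheoremGaifullin}, the algebra $H^*(\calI)$ is stably generated by $H^1(\calI)=U^*$.
In other words, $H^*(\calI)=H_A^*(\calI)$ stably.
Let
\begin{gather*}
 \calA^*=H^*(\calM,\calO(\Sp_{2g})),
\end{gather*}
and write $e_{2i-1}\in\calA^{4i-2}$ for the image of the Miller--Morita--Mumford class.
Restriction and evaluation at the identity give a homomorphism $\calA^*\to H^*(\calI)$.

\begin{lemma}\label{LemmaA}
 Stably, $\calA^*$ is a free module over $\Q[e_1,e_3,\dots]$, its quotient by the ideal $(e_1,e_3,\dots)$ is $H^*_A(\calI)$, and it is generated as an algebra by $\calA^1\cong U^*$.
\end{lemma}

\begin{proof}
 By Theorems \ref{TheoremBorel} and \ref{TheoremGaifullin}, the Hochschild--Serre spectral sequence converging to $\calA^*$ stably has $E_2=H^*(S)\otimes H^*(\calI)$.
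 For $\phi\in U^*$, the matrix coefficients $v\mapsto(y\mapsto\phi(y^{-1}v))$ define an equivariant map $U\to\calO(\Sp_{2g})$.
 It sends $[k]$ to a lift of $\phi\in H^1(\calI)$ to $\calA^1$.
 Since these classes $\phi$ stably generate $H^*(\calI)$, the spectral sequence stably degenerates.
 This proves the first two statements, and shows that $\calA^*$ is stably generated by $\calA^1$ and the classes $e_{2i-1}$.
 Finally, the formula $e_{2i-1}=[\alpha_i(k\cup\dots\cup k)]$ expresses $e_{2i-1}$ as a polynomial in elements of $\calA^1$.
\end{proof}

Filter $\calO$ by
\begin{gather*}
 W_p\calO=\{f\in\calO\mid \fa^{p+1}f=0\}.
\end{gather*}
We identify the cohomology of $\calM$ with that of the moduli space of genus $g$ curves with a non-zero tangent vector.
We use the following results of Hain \cite{Hain,HainMalcev,HainModular}.
\begin{enumerate}[(H1)]
 \item The Lie algebra $\fn$ is generated by $\fn_1=U$. Thus it is also the graded Lie algebra of the rational lower central series of $N$.
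 \item The local system $\calO$ is a union of admissible variations of mixed Hodge structure, with weight filtration $W_\bullet\calO$.
 \item If $V$ is a variation of Hodge structure of weight $w$ associated with a rational representation of $\Sp_{2g}$, then $H^1(\calM,V)$ is pure of weight $w+1$.
\end{enumerate}
For (H2), the group $\calG$ is a quotient of the relative completion of $\calM$, compatibly with mixed Hodge structures, and the weight filtration of its unipotent radical is the lower central series.
Hence $\calO$ is a union of Hodge representations of the relative completion, and these correspond to admissible variations.
By Saito's theory \cite{Saito}, cohomology with coefficients in an admissible variation has a mixed Hodge structure, compatible with cup products and long exact sequences.

By Theorem \ref{TheoremBorel} in degree one, algebraic $S$-modules are semisimple, so $W_0\calO=\calO^N=\calO(\Sp_{2g})$.
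By (H1) and Quillen's theorem \cite{Quillen}, we have $(\fa^p/\fa^{p+1})^*\cong P_p$.
Since $\calO\cong R^\vee\otimes\calO^N$, it follows that
\begin{gather}\label{grO}
 \gr^W_p\calO\cong\Hom(\fa^p/\fa^{p+1},\calO^N)\cong P_p\otimes\calO(\Sp_{2g}).
\end{gather}

Formula \eqref{differential} also defines an operator $\partial$ on $\calA^*\otimes P$.
We give $\calA^q\otimes P_p$ and $H^q_A(\calI)\otimes P_p$ the \emph{weight} $p+q$, which is preserved by $\partial$.

\begin{lemma}\label{LemmaDegenerate}
 Stably, and uniformly in $m$, we have
 \begin{gather*}
  \gr H^*(\calM,\calO)\cong H^*(\calA^*\otimes P,\partial).
 \end{gather*}
\end{lemma}

\begin{proof}
 The filtration $W_\bullet\calO$ is exhaustive and bounded below, so its spectral sequence converges to $H^*(\calM,\calO)$.
 By \eqref{grO} and the analogue of \eqref{untwist} for $\Sp_{2g}$, the terms of the first page are
 \begin{gather*}
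  H^q(\calM,\gr_p^W\calO)\cong\calA^q\otimes P_p,
 \end{gather*}
 where right translation corresponds to the diagonal action of $S$.

 The first differential is the cup product with the class of the extension of $\gr^W_p\calO$ by $\gr^W_{p-1}\calO$.
 Since $H^1(S,-)$ vanishes on algebraic modules, this class is determined on each finite-dimensional submodule by its restriction to $\calI$.
 There it is the Johnson homomorphism followed by the action $U\to\Hom(P_p,P_{p-1})$.
 Thus the first differential is $\partial$, up to sign.

 By Lemma \ref{LemmaA} and (H3), the Hodge structure on $\calA^q$ is stably pure of weight $q$.
 By (H2), the term $H^q(\calM,\gr_p^W\calO)$ is then pure of weight $p+q$, for all $p$ and $m$.
 The $s$-th differential maps a subquotient of this term to a subquotient of $H^{q+1}(\calM,\gr^W_{p-s}\calO)$, which has weight $p+q+1-s$.
 It is a morphism of Hodge structures, so it vanishes for $s\ge2$.
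\end{proof}

\begin{theorem}\label{TheoremAlbanese}
 For each $q$ there is $g_0$ such that, for all $g\ge g_0$ and $m\ge2$, the module $H^q(J_m,\Q)^{\alg}$ has an exhaustive filtration by finite-dimensional submodules with
 \begin{gather*}
  \gr H^q(J_m,\Q)^{\alg}\cong H^q\bigl(H_A^*(\calI,\Q)\otimes P,\partial\bigr)
 \end{gather*}
 as $\Sp(2g,\Z)$-representations.
\end{theorem}

\begin{proof}
 The algebra $P$ is commutative and $\fn$ acts on it by derivations, so $\calA^*\otimes P$ is a graded-commutative differential algebra.
 Consider its extension
 \begin{gather*}
  D=\calA^*\otimes P\otimes\Lambda[y_1,y_2,\dots],\qquad \partial y_i=e_{2i-1},
 \end{gather*}
 where $y_i$ is invariant, of degree $4i-3$ and weight $4i-2$.
 We compute $H^*(D)$ in two ways.

 By Lemma \ref{LemmaA}, the Koszul complex $\calA^*\otimes\Lambda[y_1,y_2,\dots]$ is stably a resolution of $H_A^*(\calI)$.
 Filtering by the grading of $P$, we see that the projection $D\to H_A^*(\calI)\otimes P$ is stably a quasi-isomorphism, uniformly in $m$.

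 On the other hand, we have $\calA^1=\partial P_1$, and $e_{2i-1}$ is a sum of products of elements of $\calA^1$.
 Hence $e_{2i-1}=\partial\beta_i$ for some $\beta_i\in\calA^{4i-3}\otimes P_1$, which we may take to be invariant by semisimplicity.
 Replacing $y_i$ by the cocycle $y_i-\beta_i$ gives
 \begin{gather*}
  H^*(D)\cong H^*(\calA^*\otimes P,\partial)\otimes\Lambda[y_1-\beta_1,y_2-\beta_2,\dots].
 \end{gather*}
 By Theorem \ref{TheoremMain} and Lemma \ref{LemmaDegenerate}, the right-hand side is stably the associated graded module of $H^*(J_m)^{\alg}$, where $d_i$ is given weight $4i-2$.
 In each degree of the stable range, its part of any given weight is finite-dimensional.
\end{proof}

\begin{remark}
 For $m=2$, the algebra $P$ is the symmetric algebra of $U^*$, and $\bigwedge^*U^*\otimes P$ is the standard resolution of $\Q$ over $\bigwedge^*U^*$.
 Theorem \ref{TheoremAlbanese} then reads
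 \begin{gather*}
  \gr H^q(\calK,\Q)^{\alg}\cong\bigoplus_{p\ge0}\Tor_p^{\bigwedge^*U^*}\bigl(H_A^*(\calI,\Q),\Q\bigr)_{p+q}\qquad(g\gg q),
 \end{gather*}
 where the last subscript is the internal degree.
 The class $d_i$ lies in the summand with $p=1$.
 It corresponds to the minimal relation $e_{2i-1}=0$, of degree $4i-2$, in the Albanese cohomology of $\calI$.
 By Katada's theorem \cite{Katada}, the stable Albanese cohomology of $\IA_n$ has no minimal relations of degree greater than two.
\end{remark}

\end{document}
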